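\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\Mod}{\operatorname{Mod}}

\begin{document}
\title{Counting curves at a given distance in the curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_g$ be the closed orientable surface of genus $g\ge2$, and let $k\ge3$. We prove that, up to homeomorphism, the number of pairs of curves on $S_g$ which are at distance $k$ in the curve graph and intersect at most $N$ times has order $N^{6g-7}(\log N)^{g(k-2)-2}$. We give a version that is uniform in $k$ and allows punctures. We also show that the number of pseudo-Anosov conjugacy classes with dilatation at most $N$ and curve graph translation length $k\in\mathbb N$ has order $N^{6g-7}(\log N)^{gk-1}$.
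\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,p}$ be an orientable surface with genus $g$ and $p$ punctures. Set $\xi=3g-3+p$ and $h=2\xi$, and assume $\xi\ge2$. The \emph{curve graph} $\C(S)$ has a vertex for each isotopy class of essential, non-peripheral simple closed curve, and an edge for each pair of classes with disjoint representatives. We write $d_S$ for its metric and $\Mod(S)$ for the mapping class group.

Distance is bounded in terms of intersection number by Hempel's inequality \cite{He},
\[ d_S(\alpha,\beta)\le 2\log_2 i(\alpha,\beta)+2. \]
Aougab \cite{Ao} strengthened this on surfaces of large complexity. In the other direction, Aougab and Taylor \cite{AT} answered a question of Margalit by building curves at distance $k$ with $O(\xi^{k-2})$ intersections. These results concern the first $N$ at which the function
\[ P_k(N)=\#\big(\{(\alpha,\beta): d_S(\alpha,\beta)=k,\ i(\alpha,\beta)\le N\}/\Mod(S)\big) \]
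becomes nonzero. The whole function records the joint distribution of distance and intersection number, and our aim is to find its size. Put
\[ b=\min\{\xi-1,\ g+p\}, \]
so that $b=g$ when $S$ is closed.

\begin{theorem}\label{main}
There is $C=C(S)>1$ such that for all $k\ge3$ (all $k\ge4$ if $\xi=2$) and all $N\ge C^k$,
\[ C^{-k}\le \frac{P_k(N)}{N^{h-1}\big(\frac{1}{k}\log N\big)^{b(k-2)-2}}\le C^k. \]
In particular, on the closed surface of genus $g$ and for fixed $k\ge3$,
\[ P_k(N)\asymp N^{6g-7}(\log N)^{g(k-2)-2}\qquad(N\to\infty). \]
\end{theorem}

By Hempel's inequality, the range of $N$ is the largest possible up to the value of $C$. For comparison, the total number of filling pairs has order $N^h$ \cite{DGZZ}, as in Mirzakhani's count of simple geodesics \cite{Mir}. So fixing the distance costs exactly one power of $N$, and each further unit of distance returns $b$ logarithms. On the torus, where distance is governed by continued fractions, each unit returns one logarithm. The additional ones come from chains of separating curves which lie between consecutive vertices of a geodesic.

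The same method counts closed geodesics in moduli space. For a pseudo-Anosov $f$, let $\lambda(f)$ be its dilatation and let $\tau(f)=\lim d_S(\alpha,f^m\alpha)/m$ be its stable translation length. Eskin and Mirzakhani \cite{EM} showed that on a closed surface there are asymptotically $N^h/(h\log N)$ conjugacy classes with $\lambda(f)\le N$.

\begin{theorem}\label{pA}
Fix integers $g\ge2$ and $k\ge1$. As $N\to\infty$, the number of conjugacy classes of pseudo-Anosov $f\in\Mod(S_g)$ with $\lambda(f)\le N$ and $\tau(f)=k$ is
\[ \asymp N^{6g-7}(\log N)^{gk-1}. \]
The number with $\lambda(f)\le N$ and $\tau(f)<k$ is $O\big(N^{6g-7}(\log N)^{gk-2}\big)$.
\end{theorem}

The proof also describes a typical pair at distance $k$.

\begin{corollary}\label{typical}
Let $S$ be closed and fix $k\ge4$. For all but a proportion $O(1/\log N)$ of the orbits counted by $P_k(N)$, all geodesics $v_0,\dots,v_k$ from $\alpha$ to $\beta$ have the same vertices $v_2,\dots,v_{k-2}$, and these are nonseparating.
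\end{corollary}

The exponent $h-1$ is familiar from the thin part of moduli space. It appears in the counts of closed geodesics avoiding a large compact set by Eskin--Mirzakhani \cite{EM} and Hamenst\"adt \cite{Ha}, who also considers very small $\tau(f)$. It appears again in Dowdall and Masur's count of reducible mapping classes \cite{DM}. Those upper bounds allow an $\epsilon$ in the exponent, which hides all dependence on $k$. We know of no earlier determination of the order of growth in Theorem \ref{main} or \ref{pA} for any $k$. We do not obtain leading constants, and we do not track the dependence of $C$ on $S$.

\section{Preliminaries}

We write $\lesssim$ and $\asymp$ for inequality and equality up to multiplicative constants. These constants, and those called $C$, depend only on $S$ and on fixed parameters such as $K$ below. They depend on $k$ only in the proofs of Theorem \ref{pA} and Corollary \ref{typical}. The results of this section, Lemma \ref{steps} and Section \ref{counting} are also used for subsurfaces. So there we allow $\xi=1$, with $\C(S)$ the Farey graph.

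Two curves \emph{cross} if their intersection number is positive, and are \emph{disjoint} otherwise. A \emph{domain} is an essential connected subsurface other than a pair of pants; annuli and $S$ itself are allowed. A \emph{side} of a curve $c$ is a component of $S\setminus c$ which is not a pair of pants. A curve \emph{cuts} a domain $V$ if its subsurface projection $\pi_V$ is nonempty, and $d_V(x,y)$ is the diameter of $\pi_V(x)\cup\pi_V(y)$. Markings are complete and clean. See \cite{MM2} for these notions.

\begin{theorem}[Masur--Minsky \cite{MM2}, Behrstock \cite{Be}]\label{proj}
There is $M\ge1$ with the following properties.
\begin{enumerate}
\item Projections of multicurves and markings have diameter at most $M$.
\item Let $V$ be properly nested in $W$, and let $x,y$ be curves or markings cutting $V$. If $d_V(x,y)>M$, then every geodesic of $\C(W)$ from $\pi_W(x)$ to $\pi_W(y)$ has a vertex that does not cut $V$.
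\item If $\partial V$ cuts $W$, $\partial W$ cuts $V$, and $x$ cuts both, then $d_V(x,\partial W)\le M$ or $d_W(x,\partial V)\le M$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Watanabe \cite{Wa}]\label{wat}
For every $E$ there is $Q\ge2$ such that any $Q$ distinct curves include two, $a$ and $a'$, which both cut some domain $V$ and satisfy $d_V(a,a')>E$.
\end{theorem}

Let $d$ be the Teichm\"uller metric on $\T=\T(S)$ and let $\Ball(X,t)$ be the ball of radius $t$. Throughout, $\ell_X$ is the \emph{square root of extremal length} on $X$. By \cite{Ke,GM}, with suprema over curves,
\begin{equation}\label{ext}
e^{d(X,Y)}=\sup_a\frac{\ell_Y(a)}{\ell_X(a)},\qquad \ell_X(c)=\sup_a\frac{i(a,c)}{\ell_X(a)}.
\end{equation}
Fix $B_0\ge1$ so that every $X$ has a pants decomposition whose curves have $\ell_X\le B_0$. Let $\pi_V(X)$ be the projection of a shortest marking of $X$. For each $K$, the number of curves with $\ell_X\le K$ is bounded independently of $X$, and their projections to any $V$ lie boundedly close to $\pi_V(X)$. We increase $M$ so that $d_V(a,X)\le M$ whenever $\ell_X(a)\le B_0$. For non-annular $V$, the map $\pi_V$ is coarsely Lipschitz on $\T$.

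\begin{theorem}[Lenzhen--Rafi \cite{LR}, Rafi \cite{Ra1,Ra2}]\label{rafi}
There is $B\ge B_0$ such that, after increasing $M$, every Teichm\"uller geodesic $X_t$ has the following properties.
\begin{enumerate}
\item If a curve has $\ell\le B_0$ at two times, it has $\ell\le B$ between them.
\item If $V$ is not an annulus and $s\le t\le t'$, then
\[ d_V(X_s,X_t)+d_V(X_t,X_{t'})\le d_V(X_s,X_{t'})+M. \]
\item Each domain $V\ne S$ has a possibly empty interval $I_V$ on which every component of $\partial V$ has $\ell<1/B_0$, such that $d_V(X_s,X_t)\le M$ whenever $[s,t]$ misses $I_V$.
\end{enumerate}
\end{theorem}

Parts (2) and (3) are stated in this form in \cite[\S2]{DDM}.

For a multicurve $\Gamma$, let $\Reg_K(\Gamma)$ be the set of $X$ with $\ell_X(c)\le K$ for all $c\in\Gamma$. Give the upper half plane $\mathbb H^2$ the metric of curvature $-4$. In the next statement, $W$ runs over the components of $S\setminus\Gamma$ other than pairs of pants, regarded as punctured surfaces.

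\begin{theorem}[Minsky {\cite[Theorems 4.2 and 6.1]{Mi}}]\label{minsky}
There is a map
\[ \Reg_K(\Gamma)\to\prod_{c\in\Gamma}\mathbb H^2\times\prod_W\T(W),\qquad X\mapsto\big((z_c),(X_W)\big), \]
which distorts distances by a bounded additive amount when the product has the sup metric. Writing $z_c=x_c+iy_c$, we have $y_c\asymp\ell_X(c)^{-2}$, and the Dehn twist $T_c$ translates $z_c$ by $1$. On curves in $W$ we have $\ell_X\asymp\ell_{X_W}$.

If $\Gamma$ is a pants decomposition, then an integral multicurve $\nu$ with Dehn--Thurston coordinates $(m_c,n_c)$, where $m_c=i(\nu,c)$, satisfies
\begin{equation}\label{DT}
\ell_X(\nu)\asymp\max_{c\in\Gamma}\frac{|n_c-m_cz_c|}{\sqrt{y_c}}.
\end{equation}
\end{theorem}

Minsky takes $K$ small. Any fixed $K$ is allowed, since $\Reg_K(\Gamma)$ lies in a bounded neighborhood of the smaller region. See also \cite[\S5]{ABEM} for \eqref{DT}.

\section{Full curves and thin intervals}\label{fullsec}

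Call a curve $c$ \emph{full} for the pair $(\alpha,\beta)$ if it crosses both curves and $d_W(\alpha,\beta)>3M$ for every side $W$ of $c$. The following lemma is the source of the exponent of $\log N$.

\begin{lemma}\label{full}
A pair at distance $k$ has no full curves if $k\le2$, and at most $b(k-2)-1$ if $k\ge3$.
\end{lemma}

\begin{proof}
Fix a geodesic $\alpha=v_0,\dots,v_k=\beta$ and let $c$ be full. If $c=v_j$, then $2\le j\le k-2$. This accounts for at most $k-3$ full curves.

Suppose $c$ is not on the geodesic. By Theorem \ref{proj}(2), each side of $c$ fails to be cut by some vertex. Hence $c$ has two sides, and each contains a vertex. Let $v_j$ be the first vertex disjoint from $c$, and let $W_c$ be the side containing it. A vertex in the other side is disjoint from $v_j$, so it is $v_{j+1}$. Thus $c$ separates $v_j$ from $v_{j+1}$, and $1\le j\le k-2$. Since $v_0,\dots,v_j$ all cut $W_c$, we have $d_{W_c}(\alpha,v_j)\le M$.

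We claim that two such curves $c,c'$ with the same index $j$ are disjoint. If they cross, then $c'$ cuts $W_c$. As $c'$ is disjoint from $v_j$, we get $d_{W_c}(\alpha,c')\le2M$, and so $d_{W_c}(\beta,c')>M$. Likewise $d_{W_{c'}}(\beta,c)>M$. This contradicts Theorem \ref{proj}(3).

The curves with index $j$ therefore form a multicurve together with $v_j$ and $v_{j+1}$, so there are at most $\xi-2$ of them. Their sides $W_c$ are nested. The genus plus the number of punctures of $W_c$ increases strictly along this chain and lies between $1$ and $g+p-1$. Hence there are at most $b-1$ curves with index $j$, and at most $(k-3)+(k-2)(b-1)$ full curves in all.
\end{proof}

Next we cut a Teichm\"uller geodesic into pieces, on each of which some curve has bounded length. Let $X_t$ be either a segment with $0\le t\le T$ or the axis of a pseudo-Anosov. For a curve $c$, let $J_c$ be the smallest interval containing all times at which $\ell_{X_t}(c)\le B_0$. These compact intervals form a locally finite cover. By Theorem \ref{rafi}(1), each time lies in boundedly many of them.

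Let $t_j$ be the left endpoints, in increasing order, of the intervals that are maximal under inclusion. Let $c_j$ be a curve whose interval is the maximal one starting at $t_{j-1}$. For a segment with $n$ maximal intervals, $t_0=0$ and we put $t_n=T$. For an axis, choose the $c_j$ equivariantly. The curves $c_j$ are distinct, and
\begin{equation}\label{decomp}
\ell_{X_t}(c_j)\le B\ \text{ for } t\in[t_{j-1},t_j],\qquad \ell_{X_{t_{j-1}}}(c_j)=B_0,
\end{equation}
except that the equality may fail for the first piece of a segment.

\begin{lemma}\label{steps}
For $i<j$ we have $j-i\lesssim d_S(X_{t_i},X_{t_j})+1$.
\end{lemma}

\begin{proof}
The argument is in the spirit of the antichain lemma of Rafi and Schleimer \cite{RS}. If a maximal interval starts inside another, it contains the right endpoint of that other interval. So there is a constant $Q_0$ such that each $J_c$ contains $t_m$ for at most $Q_0$ indices $m$.

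Take $Q$ from Theorem \ref{wat} with $E=7M$. Divide the indices from $i$ to $j$ into blocks of $QQ_0$ consecutive indices, discarding the remainder. We identify a block with the time interval it spans. It suffices to bound the number of blocks.

Choose a curve $a_m$ with $\ell_{X_{t_m}}(a_m)\le B_0$ for each $m$. A block gives at least $Q$ distinct curves, so it has indices $m<m'$ and a domain $V$ with $d_V(a_m,a_{m'})>7M$. Call $V$ the \emph{label} of the block. Then $d_V(X_{t_m},X_{t_{m'}})>5M$, and we claim that
\begin{equation}\label{label}
d_V(X_s,X_t)>3M\quad\text{whenever $[s,t]$ contains the block.}
\end{equation}
If $V$ is not an annulus, this is Theorem \ref{rafi}(2). If it is, its core crosses $a_m$ and $a_{m'}$, so $t_m,t_{m'}\notin I_V$ by \eqref{ext}. Hence $I_V$ lies between these two times, and Theorem \ref{rafi}(3) gives \eqref{label}.

Let $W$ be non-annular, and consider the blocks in $[s,t]$ whose labels are properly nested in $W$. By \eqref{label} and Theorem \ref{proj}(2), each such label is missed by a vertex of a fixed geodesic from $\pi_W(X_s)$ to $\pi_W(X_t)$. So it is nested in the annulus about that vertex or in a component of its complement in $W$. We conclude:
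\begin{itemize}
\item[$(*)$] each of these labels is nested in one of at most $3(d_W(X_s,X_t)+1)$ domains properly nested in $W$.
\end{itemize}

Now we show, by induction on the complexity of a domain $W\ne S$, that boundedly many blocks have label nested in $W$. The interval $I_W$ lies in some $J_c$, so it meets at most two blocks. The other blocks lie in at most two intervals $[s,t]$ with $d_W(X_s,X_t)\le M$. By \eqref{label}, none of them has label $W$. This settles the case of an annulus, and otherwise $(*)$ gives the inductive step.

Finally, $(*)$ with $W=S$ bounds the number of blocks with label other than $S$. Repeated use of Theorem \ref{rafi}(2) shows that at most $d_S(X_{t_i},X_{t_j})$ blocks have label $S$.
\end{proof}

\section{Warm-up}

We explain informally where the answer comes from when $S$ is closed and $k=3$. Nothing in this section is used later.

Take disjoint separating curves $\gamma_1,\dots,\gamma_{g-1}$, where $\gamma_j$ has genus $j$ to its left. Put nonseparating curves $\gamma_0$ and $\gamma_g$ in the two end tori. Fix $\alpha$ disjoint from $\gamma_0$ and $\beta$ disjoint from $\gamma_g$. Let $F=f_1\cdots f_{g-1}$, where $f_j$ preserves $\gamma_j$ and each of its sides. However complicated the $f_j$ are, $F\gamma_g$ remains to the right of $\gamma_1$. Therefore
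\[ \alpha,\ \gamma_0,\ F\gamma_g,\ F\beta \]
is a path of length three.

About $n^{h-1}$ choices of $f_j$ stretch lengths by a factor of at most $n$. The sides contribute $n^{h-2}$ and twisting contributes $n$. If the stretch factors $n_j$ have product at most $N$, then $i(\alpha,F\beta)\lesssim N$. Summing over the dyadic sizes of the $n_j$ gives $N^{h-1}(\log N)^{g-2}$ choices.

For the lower bound we must see that many of these choices give different orbits. For the upper bound we must see that only a full curve can contribute a logarithm. This requires counting estimates with no polynomial loss, even deep in the thin part.

\section{Counting in Teichm\"uller space}\label{counting}

Define
\[ u_t(X)=\prod_c\max\big\{1,(e^t\ell_X(c))^{-1/2}\big\},\qquad u=u_0, \]
where $c$ runs over all curves and $t\ge0$. At most $\xi$ factors exceed $1$, so $\log u$ is Lipschitz. Also
\begin{equation}\label{decay}
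u_t(X)\le\max\{1,e^{-t/2}u(X)\}.
\end{equation}
On $\Reg_K(\Gamma)$ we have $u(X)\asymp\prod_c y_c^{1/4}\prod_Wu(X_W)$. Weights of this kind are used in \cite{ABEM,EM}. We take a small exponent so that sums over the depth of a curve converge.

There is $\rho$ such that a ball of any fixed radius is covered by boundedly many balls of radius $\rho$. Indeed, it is covered by boundedly many regions $\Reg_{B_0}(\Gamma)$ with $\Gamma$ a pants decomposition, and Theorem \ref{minsky} applies to each. Fix one $\rho$ for $S$ and all its subsurfaces. The \emph{size} of $\mathcal A\subset\T$ is
\[ \|\mathcal A\|=\inf\Big\{\sum_i u(Z_i):\ \mathcal A\subset\bigcup_i\Ball(Z_i,\rho)\Big\}. \]
Define size in $\mathbb H^2$ in the same way, using the weight $y^{1/4}$. By Theorem \ref{minsky}, the size of a subset of $\Reg_K(\Gamma)$ is $\lesssim$ the product of the sizes of its images in the factors.

\begin{lemma}\label{curves}
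Let $X\in\T$ and $t\ge0$.
\begin{enumerate}
\item If every curve has $\ell_X\ge e^{-t}$, then $\lesssim e^{ht}$ integral multicurves have $\ell_X\le e^t$.
\item If $\ell_X(c)\le K$, then $\lesssim e^{(h-2)t}$ curves disjoint from $c$ have $\ell_X\le e^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{DT} to a pants decomposition $\Gamma$ of bounded length, chosen to contain $c$ in case (2). For $a\in\Gamma$ we get $m_a\lesssim e^t/\sqrt{y_a}$ and $|n_a-m_ax_a|\lesssim e^t\sqrt{y_a}$. Since $y_a\gtrsim1$, there are $\lesssim e^{2t}$ solutions with $m_a\ge1$. In case (1) we have $\sqrt{y_a}\lesssim e^t$, so the same holds for $m_a=0$. In case (2), a connected curve not in $\Gamma$ has $n_a=0$ whenever $m_a=0$, and in particular $(m_c,n_c)=(0,0)$.
\end{proof}

\begin{lemma}\label{horo}
Suppose that $\Gamma$ is a pants decomposition or that $X\in\Reg_K(\Gamma)$. For $c\in\Gamma$, the image of $\Ball(X,t)\cap\Reg_K(\Gamma)$ under $z_c$ has size
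\[ \lesssim \frac{e^t}{\ell_X(c)}\min\big\{1,(e^t\ell_X(c))^{1/2}\big\}. \]
\end{lemma}

\begin{proof}
Put $L=e^t/\ell_X(c)$ and $y_*=\max\{1,(e^t\ell_X(c))^{-2}\}$. We claim that there is $x_*$ such that every $x+iy$ in the image satisfies
\[ y_*\lesssim y\lesssim L^2,\qquad |x-x_*|\lesssim L\sqrt y. \]
The bounds on $y$ follow from \eqref{ext}. If $X\in\Reg_K(\Gamma)$, the bound on $x$ follows from the distance formula in $\mathbb H^2$, with $x_*=x_c(X)$. If $\Gamma$ is a pants decomposition, use \eqref{ext} to choose a curve $a$ with $m_c(a)\ge\ell_X(a)\ell_X(c)/2$. Then \eqref{DT} gives $|n_c(a)-m_c(a)x|\lesssim e^t\ell_X(a)\sqrt y$, and we take $x_*=n_c(a)/m_c(a)$.

The part of this region between heights $y$ and $2y$ is covered by $\lesssim L/\sqrt y$ balls. Summing $Ly^{-1/4}$ over dyadic $y\gtrsim y_*$ gives the lemma.
\end{proof}

\begin{lemma}\label{ball}
For all $X\in\T$ and $t\ge0$ we have $\|\Ball(X,t)\|\lesssim e^{ht}u_t(X)$.
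\end{lemma}

\begin{proof}
We induct on $\xi$. If some curve has $\ell_X(c)\le e^{-t}$, the ball lies in $\Reg_1(c)$. By Lemma \ref{horo}, its image under $z_c$ has size $\lesssim e^{2t}(e^t\ell_X(c))^{-1/2}$. The numbers $h(W)$ for the sides of $c$ add up to $h-2$, so the inductive hypothesis finishes this case.

Otherwise we encode points by multicurves, as in \cite[\S5]{ABEM}. The ball is covered by the regions $\Reg_{B_0}(\Gamma)$, where $\Gamma$ runs over pants decompositions whose curves have $\ell_X\le B_0e^t$. Lemma \ref{horo} gives
\[ \|\Ball(X,t)\|\lesssim\sum_\Gamma\prod_{c\in\Gamma}\big\lfloor B_0e^t/\ell_X(c)\big\rfloor. \]
The right side counts the multicurves $\sum_{c\in\Gamma}w_cc$ with integer weights $1\le w_c\le B_0e^t/\ell_X(c)$. These have $\ell_X\le\xi B_0e^t$, so Lemma \ref{curves}(1) applies.
\end{proof}

Combining Lemmas \ref{horo} and \ref{ball}, if $\ell_X(c)\le K$ then
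\begin{equation}\label{thin}
\|\Ball(X,t)\cap\Reg_K(c)\|\lesssim\frac{e^{(h-1)t}}{\ell_X(c)}\min\big\{1,(e^t\ell_X(c))^{1/2}\big\}\prod_Wu_t(X_W).
\end{equation}

We will compose such estimates as follows. Suppose that, under some rule, the points reachable from any ball $\Ball(Z,\rho)$ form a set of size at most $\kappa u(Z)$. Then the points reachable from any set $\mathcal A$ form a set of size at most $\kappa\|\mathcal A\|$. In the estimates below, letting $X$ vary over a ball of bounded radius only enlarges $K$ and $t$ by bounded amounts.

\begin{lemma}\label{slow}
The set of $Y\in\Ball(X,t)$ with $d_S(X,Y)\le K$ has size $\lesssim e^{(h-1/4)t}u(X)$.
\end{lemma}

\begin{proof}
The right side of \eqref{thin} is $\lesssim e^{(h-1/2)t}u(X)$, and there are boundedly many choices of $c$. By Lemma \ref{steps}, the geodesic from $X$ to $Y$ has at most $n=n(K)$ pieces, on each of which some curve has $\ell\le B$. Round their lengths up to integers and compose. There are $\lesssim(1+t)^n$ choices of lengths, and each gives a set of size $\lesssim e^{(h-1/2)t}u(X)$.
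\end{proof}

Given $K$, say that there is a \emph{step of length $t$} from $X$ to $Y$ if $d(X,Y)\le t$ and some curve $c$ has
\[ K^{-1}\le\ell_X(c)\le K,\qquad \ell_Y(c)\le K. \]
The step is \emph{deficient} if $d_W(X,Y)\le K$ for some side $W$ of $c$. The following is our main counting estimate.

\begin{theorem}\label{step}
The points reached from $X$ by a step of length $t$ form a set of size $\lesssim e^{(h-1)t}u_t(X)$. Those reached by a deficient step form a set of size $\lesssim e^{(h-5/4)t}u(X)$.
\end{theorem}

\begin{proof}
There are boundedly many choices of $c$, so the first bound is \eqref{thin}. If $d_W(X,Y)\le K$, then $d_W(X_W,Y_W)$ is bounded, because $\ell_X\asymp\ell_{X_W}$ and $\ell_Y\asymp\ell_{Y_W}$. We can then use Lemma \ref{slow} in place of Lemma \ref{ball} in the factor $\T(W)$.
\end{proof}

\section{Upper bounds}

We need two further observations. The first describes moduli space. There are finitely many types of pants decomposition, and each twist parameter can be moved into $[0,1]$. Letting the $y_c$ run over dyadic values, we obtain a set $\mathcal Z\subset\T$ such that every point has a $\Mod(S)$-translate within bounded distance of some $Z\in\mathcal Z$, and
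\begin{equation}\label{converge}
\sum_{Z\in\mathcal Z}u(Z)^{-\epsilon}<\infty\quad\text{for every }\epsilon>0.
\end{equation}
By Theorem \ref{minsky}, there are $\gtrsim\prod_cy_c\asymp u(Z)^4$ multitwists about the pants decomposition of $Z$ which move $Z$ a bounded distance. Conversely, $\lesssim u(Z)^4$ mapping classes move $Z$ a given bounded distance, since they lie in boundedly many cosets of the group of these multitwists.

The second is a summation. Let $r\ge1$ and $R$ be integers, and let $I\subset\{1,\dots,n\}$ have at most $r$ elements. Summing over positive integers $s_j$, we have
\begin{equation}\label{sum}
\sum_{s_1+\dots+s_n\le R}\ \prod_{j\in I}e^{(h-1)s_j}\prod_{j\notin I}e^{(h-9/8)s_j}\le 2\cdot 8^n\,e^{(h-1)R}\binom{R+r-1}{r-1}.
\end{equation}
Indeed, fix the $s_j$ with $j\notin I$. The binomial coefficient bounds the number of ways to choose the others with a given total. Sum the geometric series in that total, and then use $\sum_{s\ge1}e^{-s/8}\le8$.

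\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Put $r=b(k-2)-1\ge1$. Let $(\alpha,\beta)$ have distance $k$, with $T=\log i(\alpha,\beta)\le\log N$. The square tiling dual to $\alpha\cup\beta$ has one horizontal and one vertical cylinder. It determines a Teichm\"uller geodesic with
\[ \ell_{X_t}(\alpha)=e^t,\qquad\ell_{X_t}(\beta)=e^{T-t}. \]
Decompose $[0,T]$ as in Section \ref{fullsec}. By Lemma \ref{steps} there are $n\lesssim k$ pieces.

Let $m$ be the last index with $c_m$ disjoint from $\alpha$, or $0$ if there is none. Let $m'$ be the first index after $m$ with $c_{m'}$ disjoint from $\beta$, or $n+1$ if there is none. Set $X=X_{t_m}$ and $Y=X_{t_{m'-1}}$. Then $\alpha$ is disjoint from a curve with $\ell_X\le B$, namely $c_m$ or $\alpha$ itself. By Lemma \ref{curves}(2), knowing $X$ up to bounded distance leaves $\lesssim e^{(h-2)t_m}$ choices for $\alpha$. Likewise, knowing $Y$ up to bounded distance leaves $\lesssim e^{(h-2)(T-t_{m'-1})}$ choices for $\beta$.

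Take $K=\max\{B,7M\}$. For $m<j<m'$, the $j$th piece is a step with curve $c_j$. This follows from \eqref{decomp}, together with the remark that $\ell_{X_0}(c_1)\ge1$ if $c_1$ crosses $\alpha$. If this step is not deficient, Theorem \ref{rafi}(2) gives $d_W(X_0,X_T)>5M$ for each side $W$ of $c_j$, so $c_j$ is full. The $c_j$ are distinct. By Lemma \ref{full}, at most $r$ of the steps are not deficient.

Round the lengths of the steps and of the two end intervals up to positive integers $s_j$. Their sum is at most $R=\lfloor\log N\rfloor+n+2$. There are at most $C^k$ choices for the number of steps and for which are deficient. Fix $Z\in\mathcal Z$. Composing the estimates of Theorem \ref{step} and using \eqref{sum}, the number of pairs whose point $X$ is within a given bounded distance of $Z$ is at most
\[ C^k\,u(Z)\,N^{h-1}\binom{R+r-1}{r-1}. \]

Every orbit has such a representative for some $Z$. It then has $\gtrsim u(Z)^4$ of them, since no nontrivial multitwist fixes a filling pair. Divide by $u(Z)^4$ and sum over $Z$ using \eqref{converge}. Since $N\ge C^k$, the binomial coefficient is at most $C^k(\frac1k\log N)^{r-1}$, as required.
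\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{pA}]
Let $\tau(f)\le k$ and $T=\log\lambda(f)\le\log N$. Decompose the axis of $f$ as in Section \ref{fullsec}. By \eqref{decomp}, every piece is a step, with $K$ as above. Suppose a period has $n$ steps, of which $n'$ are not deficient. Lemma \ref{steps}, applied over many periods, shows that $n\lesssim k$.

Let $\alpha$ have $\ell\le B_0$ at the start of a period. Among the curves $c_j$ in the next $m$ periods, all but a number bounded independently of $m$ cross both $\alpha$ and $f^m\alpha$. So this pair has at least $mn'-O(1)$ full curves. Lemma \ref{full} gives $n'\le g\tau(f)$. Thus $n'\le r$, where $r=gk$ in the first count and $r=gk-1$ in the second.

Start the period at the initial point $X$ of its longest step, whose length is at least $T/n$. Every curve $c$ crosses one of $fc,\dots,f^\xi c$, so \eqref{ext} gives $1\le e^{\xi T}\ell_X(c)^2$. Hence $\log u(X)\lesssim T$. By Theorem \ref{step} and \eqref{decay}, there is $\epsilon=\epsilon(g,k)>0$ such that the first step, of rounded length $s$, leads to a set of size
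\[ \lesssim e^{(h-1)s}u(X)^{1-\epsilon},\quad\text{or}\quad\lesssim e^{(h-9/8)s}u(X)^{1-\epsilon}\ \text{ if it is deficient.} \]

Now consider all $f$ whose point $X$ is within a given bounded distance of $Z\in\mathcal Z$. Composing and using \eqref{sum}, the points $fX$ form a set of size $\lesssim u(Z)^{1-\epsilon}N^{h-1}(\log N)^{r-1}$. A ball of radius $\rho$ meeting this set has weight $\asymp u(Z)$, and it accounts for $\lesssim u(Z)^4$ elements $f$. So there are
\[ \lesssim u(Z)^{4-\epsilon}N^{h-1}(\log N)^{r-1} \]
such elements. Every conjugacy class has $\gtrsim u(Z)^4$ such representatives for some $Z$, since a pseudo-Anosov commutes with no nontrivial multitwist. We conclude by \eqref{converge}.
\end{proof}

\section{Lower bounds}

Like Aougab and Taylor \cite{AT}, we build geodesics by forcing large subsurface projections. In place of powers of a Dehn twist, we use a positive proportion of the whole stabilizer of a curve.

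Fix distinct disjoint curves $\gamma_0,\dots,\gamma_b$ such that for $0<j<b$, the curve $\gamma_j$ separates the earlier ones from the later ones. To find them, cut off one handle or puncture at a time. If $g\ge2$, the two end curves are nonseparating curves in one-holed tori. If $g=1$, one of them instead surrounds two punctures, and if $g=0$ both do. Extend the sequence to all integers by $\gamma_{-j}=\gamma_j=\gamma_{j+2b}$.

Fix a marking $\mu$ whose base contains these curves, and let $\gamma_j^*$ be the transversal of $\gamma_j$. If $S$ is closed, choose $\mu$ invariant under the half-turn $\sigma$ which reverses the chain, so that $\sigma\gamma_j=\gamma_{j+g}$. Fix also a point $O\in\T$.

Let $V$ be properly nested in $W$. We say $V$ is \emph{near} a marking $\nu$ if some curve of $\nu$ cuts $W$ but not $V$. By Theorem \ref{proj}(1), in that case
\begin{equation}\label{near}
d_W(\nu,w)\le3M\quad\text{for every curve $w$ that cuts $W$ but not $V$.}
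\end{equation}
Let $G_j$ be the stabilizer of the oriented curve $\gamma_j$. Given $A$ and $D$, call $f\in G_j$ \emph{admissible} if for each side $W$ of $\gamma_j$:
\begin{enumerate}
\item[(i)] $d_W(\mu,f\mu)\ge A$;
\item[(ii)] $d_V(\mu,f^{\pm1}\mu)\le D$ for every $V$ properly nested in $W$ and near $\mu$.
\end{enumerate}

\begin{lemma}\label{many}
There is $D$ such that for every $A$ and all large $t$, the number of admissible $f\in G_j$ with $d(O,fO)\le t$ is $\gtrsim e^{(h-1)t}$.
\end{lemma}

\begin{proof}
For each side $W$ there are $\asymp e^{h(W)t}$ pure mapping classes $f_W$ moving $O_W$ at most $t$ \cite{ABEM}; see also \cite[Theorem 1.1]{DM}. Any choice of these lifts to some $f\in G_j$. By \eqref{ext} and Theorem \ref{minsky}, $(fO)_W$ is boundedly close to $f_WO_W$, and $\gtrsim e^t$ of the lifts $T_{\gamma_j}^mf$ move $O$ at most $t+C$. So $G_j$ has $\gtrsim e^{(h-1)t}$ elements moving $O$ at most $t$.

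We arrange (ii) by multiplying by elements of a finite set, a device used in \cite{AMS}. Choose $\phi_1,\dots,\phi_5\in G_j$ which restrict on each side $W$ to high powers of independent pseudo-Anosovs. Since $\C(W)$ is hyperbolic \cite{MM1}, we may assume that a geodesic starting in $\pi_W(\mu)$ comes within $3M$ of at most one of the sets $\pi_W(\phi_a\mu)$.

Given $f\in G_j$, we seek $(a,a')$ such that in each $\C(W)$, a geodesic from $\mu$ to $f\phi_{a'}\mu$ stays farther than $3M$ from $\phi_a\mu$, and a geodesic from $\mu$ to $f^{-1}\phi_a\mu$ stays farther than $3M$ from $\phi_{a'}\mu$. Each side excludes at most $10$ of the $25$ pairs, so one exists. Put $f'=\phi_a^{-1}f\phi_{a'}$. For $V$ as in (ii), \eqref{near} and Theorem \ref{proj}(2) give
\[ d_V(\phi_a^{-1}\mu,f'\mu)\le M,\qquad d_V(\phi_{a'}^{-1}\mu,f'^{-1}\mu)\le M. \]
Thus $f'$ satisfies (ii) with $D=M+\sup_{a,V}d_V(\mu,\phi_a^{-1}\mu)$, which is finite. The map $f\mapsto f'$ is at most $25$-to-one and changes $d(O,fO)$ by a bounded amount.

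Finally, by Theorem \ref{step} with $K$ large in terms of $A$, only $O(e^{(h-5/4)t})$ elements fail (i).
\end{proof}

Fix this $D$, and set $E=D+2M$ and $A=2E+6M$. An \emph{admissible sequence} is a sequence of mapping classes $F_j$, indexed by $\{0,\dots,r\}$ or by $\mathbb Z$, such that each $f_j=F_{j-1}^{-1}F_j$ is an admissible element of $G_j$. Set
\[ \mu_j=F_j\mu,\quad c_j=F_j\gamma_j,\quad c_{j+1}=F_j\gamma_{j+1},\quad \beta_j=F_j\gamma_j^*,\quad\alpha_{j+1}=F_j\gamma_{j+1}^*. \]
The two formulas for the curves $c_j$ agree. All four curves displayed belong to $\mu_j$. The next lemma is an induction with Behrstock's inequality, of the kind found in \cite{CLM}.

\begin{lemma}\label{prop}
Let $i\le j\le l$ and let $W$ be a side of $c_j$. Then $\alpha_i$ and $\beta_l$ cross $c_j$, and:
\begin{enumerate}
\item $d_W(\alpha_i,\mu_{j-1})\le E$ and $d_W(\beta_l,\mu_j)\le E$.
\item Let $V$ be properly nested in $W$. If $V$ is near $\mu_j$, then $\alpha_i$ cuts $V$ and $d_V(\alpha_i,\mu_j)\le E$. If $V$ is near $\mu_{j-1}$, then $\beta_l$ cuts $V$ and $d_V(\beta_l,\mu_{j-1})\le E$.
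\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $\alpha=\alpha_i$. For $j=i$, the curve $\alpha$ crosses $c_j$ and belongs to $\mu_{j-1}$, so (1) holds.

Suppose that $\alpha$ crosses $c_j$ and (1) holds for $j$, and let $V$ be near $\mu_j$. Since $d_W(\mu_{j-1},\mu_j)\ge A>E+4M$, \eqref{near} shows that $V$ is cut by $\alpha$ and by every vertex of a geodesic from $\pi_W(\alpha)$ to $\pi_W(\mu_{j-1})$. Hence $d_V(\alpha,\mu_{j-1})\le M$. By (ii) we have $d_V(\mu_{j-1},\mu_j)\le D$. This proves (2) for $j$.

Now let $W$ be the side of $c_j$ containing $c_{j+1}$. The annulus about $c_{j+1}$ is near $\mu_j$, so $\alpha$ crosses $c_{j+1}$. Let $W'$ be a side of $c_{j+1}$. If it does not contain $c_j$, it is properly nested in $W$ and near $\mu_j$, and (2) gives $d_{W'}(\alpha,\mu_j)\le E$. If it contains $c_j$, we use $d_W(\alpha,c_{j+1})\ge A-E-M>M$. Theorem \ref{proj}(3) gives $d_{W'}(\alpha,c_j)\le M$, and so $d_{W'}(\alpha,\mu_j)\le2M$. This proves (1) for $j+1$.
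\end{proof}

In particular,
\begin{equation}\label{margin}
d_W(\alpha_i,\beta_l)\ge6M\quad\text{for } i\le j\le l\text{ and each side $W$ of }c_j.
\end{equation}

\begin{corollary}\label{geod}
Let $i\le l$, with $i-1$ and $l+1$ divisible by $b$. Then
\[ \alpha_i,\ c_{i-1},\ c_{i-1+b},\ \dots,\ c_{l+1},\ \beta_l \]
is a geodesic, and the full curves of $(\alpha_i,\beta_l)$ are exactly $c_i,\dots,c_l$.
\end{corollary}

\begin{proof}
Let $m$ be divisible by $b$. For $m<j<m+b$, the sides of the curves $\gamma_j$ that contain $\gamma_{m+b}$ decrease with $j$, and $f_j$ preserves the $j$th of them. So $f_{m+1}\cdots f_{m+b-1}\gamma_{m+b}$ is disjoint from $\gamma_m$. That is, $c_m$ and $c_{m+b}$ are disjoint. The displayed sequence is therefore a path, and its length $k$ satisfies $b(k-2)-1=l-i+1$.

The curves $c_i,\dots,c_l$ are full by \eqref{margin}. They are distinct, because $\alpha_{j+1}$ is disjoint from $c_j$ and crosses all the later ones. Both claims now follow from Lemma \ref{full}.
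\end{proof}

\begin{lemma}\label{rigid}
There is a finite set $\Sigma\subset\Mod(S)$ with the following property. Let $(F_j)$ and $(F'_j)$ be admissible sequences. Suppose they are indexed by $\{0,\dots,r\}$ and have the same curves $\alpha_1,c_1,\dots,c_r,\beta_r$, or are indexed by $\mathbb Z$ and have the same curves $c_j$. Then $F_j^{-1}F'_j\in\Sigma$ for all $j$.
\end{lemma}

\begin{proof}
By the distance formula \cite{MM2}, it suffices to show that the given curves determine every $\pi_V(\mu_j)$ up to bounded error. Take a finite sequence and $0<j<r$. There are three cases.
\begin{itemize}
\item If $c_j$ or $c_{j+1}$ cuts $V$, its projection is close to that of $\mu_j$.
\item If not, and $V$ is nested in the side of $c_j$ containing $c_{j+1}$, then $d_V(\alpha_1,\mu_j)\le E$ by Lemma \ref{prop}(2).
\item Otherwise $V$ is nested in the side of $c_{j+1}$ containing $c_j$, and $d_V(\beta_r,\mu_j)\le E$.
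\end{itemize}
For $j=0$, either $\alpha_1$ or $c_1$ cuts $V$, or else $V$ is properly nested in a side of $c_1$ and near $\mu_0$. In the last case $d_V(\beta_r,\mu_0)\le E$. The case $j=r$ is symmetric.

For an infinite sequence, argue in the same way with $\alpha_i$ and $\beta_l$ for $i\ll j\ll l$. Then replace them by the disjoint curves $c_{i-1}$ and $c_{l+1}$. These cut $V$ in the second and third cases, since by Corollary \ref{geod} each fills $S$ together with $c_j$.
\end{proof}

We now count sequences. List the admissible elements of $G_j$ in order of $d(O,fO)$. By Lemma \ref{many}, the $m$th one moves $O$ at most $C+(\log m)/(h-1)$. For an integer $s\ge1$, take those numbered in $(e^{(h-1)(s-1)},e^{(h-1)s}]$. These sets are disjoint, and the $s$th has at least $\frac12e^{(h-1)s}$ elements. Summing over $s_1+\dots+s_r=R$, we find at least
\begin{equation}\label{tuples}
2^{-r}e^{(h-1)R}\binom{R-1}{r-1}
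\end{equation}
admissible sequences $1=F_0,F_1,\dots,F_r$ with $d(O,F_rO)\le R+Cr$.

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Put $r=b(k-2)-1$. By Corollary \ref{geod}, each of these sequences gives a pair $(\alpha_1,\beta_r)$ at distance $k$. By \eqref{ext}, $i(\alpha_1,\beta_r)\lesssim e^{d(O,F_rO)}$, which is at most $N$ for $R=\lfloor\log N-Ck\rfloor$. When $\log N$ exceeds a large multiple of $k$, the quantity \eqref{tuples} is at least $C^{-k}N^{h-1}(\frac1k\log N)^{r-1}$.

It remains to show that at most $C^k$ sequences give the same orbit. Multiply each on the left by a mapping class so that they all give the same pair $(\alpha,\beta)$. This does not change the $f_j$. By Corollary \ref{geod}, they all have the same set $\{c_1,\dots,c_r\}$. Moreover $d_S(\alpha,c_j)=j/b+O(1)$, so this set occurs in at most $C^k$ orderings. If two sequences give the same ordering, Lemma \ref{rigid} shows that $f'_j=\psi_{j-1}^{-1}f_j\psi_j$ with all $\psi_j\in\Sigma$. So each ordering comes from at most $|\Sigma|^{r+1}$ sequences.
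\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{pA}]
Put $r=gk$. Given a sequence counted in \eqref{tuples}, set $f=F_r\sigma^k$ and extend the sequence to $\mathbb Z$ by $F_{j+r}=fF_j\sigma^{-k}$. The extension is admissible because $\sigma\mu=\mu$, and $c_{j+r}=fc_j$. By Corollary \ref{geod}, the curves $c_{mg}$ form a bi-infinite geodesic, which $f$ translates by $k$. So $f$ is pseudo-Anosov with $\tau(f)=k$. Also $\log\lambda(f)\le d(O,fO)\le\log N$ for $R=\lfloor\log N-C\rfloor$. By \eqref{tuples}, it suffices to show that boundedly many sequences give each conjugacy class.

Fix a sequence $(F_j)$ giving $f$. Multiply any other sequence $(F'_j)$ giving a conjugate of $f$ on the left, so that $F'_{j+r}=fF'_j\sigma^{-k}$. The distances $d_S(\alpha_i,\alpha'_i)$ and $d_S(\beta_l,\beta'_l)$ are periodic, hence bounded. For fixed $j$ and $i\ll j\ll l$, geodesics realizing these distances stay far from $c'_j$. By \eqref{margin} and Theorem \ref{proj}(2), the curve $c'_j$ is then full for $(\alpha_i,\beta_l)$. By Corollary \ref{geod}, it is one of the curves $c_m$.

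After multiplying by a power of $f$, we may assume $c'_0\in\{c_0,\dots,c_{r-1}\}$. Both sequences satisfy $d_S(c_i,c_j)=|i-j|/g+O(1)$. So there are boundedly many possibilities for $c'_0,\dots,c'_{r-1}$, and these determine all the $c'_j$. By Lemma \ref{rigid}, each possibility comes from at most $|\Sigma|^{r+1}$ sequences.
\end{proof}

\begin{proof}[Proof of Corollary \ref{typical}]
Let $r=g(k-2)-1$. The proof of the upper bound, with $r-1$ in place of $r$, shows that $O(N^{h-1}(\log N)^{r-2})$ orbits have fewer than $r$ full curves. By Theorem \ref{main}, this is a proportion $O(1/\log N)$.

For the other pairs, the count in Lemma \ref{full} is an equality for every geodesic. So each of $v_2,\dots,v_{k-2}$ is full, and is separated from the next vertex by $g-1$ nested curves. It therefore lies in a one-holed torus and is nonseparating. By Theorem \ref{proj}(2), a nonseparating full curve lies on every geodesic from $\alpha$ to $\beta$.
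\end{proof}

\end{document}
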